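\documentclass{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{conjA}{Conjecture A}
\newtheorem*{conjB}{Conjecture B}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{exam}[equation]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\gal}{\widehat{\mu}}
\newcommand{\gro}{\mathbf{K}}
\newcommand{\Var}{\mathrm{Var}}
\DeclareMathOperator{\Vol}{Vol}
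\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title[Logarithmic symmetries and the monodromy conjecture]{Logarithmic symmetries with applications to the strong motivic monodromy conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strong monodromy conjecture of Igusa, Denef and Loeser for every polynomial $f$ such that the annihilator of $f^s$ is generated by operators of order one. This covers, in any number of variables, all hypersurfaces whose Jacobian ideal is of linear type, and in particular all locally quasi-homogeneous free divisors. The result holds in the Grothendieck ring of varieties with monodromy action, and over every $p$-adic field, with no condition on the reduction. We deduce it from a theorem on arbitrary polynomials, which locates the poles of these zeta functions by means of two characters on logarithmic vector fields.
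\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic zero and let $f\in k[x_1,\ldots,x_n]$ be a non-constant polynomial. The motivic zeta function $Z_f(T)$ of Denef and Loeser is a rational power series over a Grothendieck ring of varieties \cite{DL98,DL01}. Its value at infinity is, up to sign, the motivic nearby fiber of $f$. Its poles are much less well understood. Every divisor on a log resolution of $f$ gives a candidate pole, most of these candidates cancel, and the strong monodromy conjecture predicts that the remaining ones are roots of the Bernstein--Sato polynomial $b_f(s)$.

Nicaise and Payne \cite{NP} proved identities between motivic nearby fibers by using a $\Gm$-action to discard regions whose volumes are hard to compute. We use a similar principle to discard poles. Here no group action is given in advance. We obtain one formally at each point, from the vector fields tangent to the hypersurface.

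\subsection{The resonance theorem}
A vector field $\delta$ is \emph{logarithmic} if $\delta(f)\in(f)$. Let $x$ be a point of $f^{-1}(0)$ with values in an extension of $k$, and let $L_x$ be the space of values at $x$ of the logarithmic vector fields. A logarithmic vector field $\delta$ that vanishes at $x$ acts on the conormal space $L_x^{\perp}\subset\fm_x/\fm_x^2$. We set
$$\tau(\delta)=\operatorname{trace}(\delta\,|\,L_x^{\perp}),\qquad \chi(\delta)=(\delta(f)/f)(x).$$
We say that $s_0\in\Q$ is \emph{resonant at $x$} if $\tau(\delta)+s_0\chi(\delta)=0$ for all such $\delta$. We write $\Res(f)$ for the set of rational numbers that are resonant at some point of $f^{-1}(0)$. Our main tool is the following result (Theorems~\ref{thm:padic} and~\ref{thm:motivic}).

\begin{thm*}
For every $f$, the poles of the motivic zeta function $Z_f(T)$ lie in $\Res(f)\cup\{-1\}$. If $k$ is a $p$-adic field, then the real parts of the poles of all Igusa zeta functions of $f$ lie in $\Res(f)$.
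\end{thm*}

\noindent The Grothendieck ring is not a domain, so the first assertion needs a definition. We say that a series \emph{has poles in} a set $P\subset\Q$ if it becomes a polynomial after multiplication by finitely many factors $1-\LL^{-a}T^b$ with $b>0$ and $-a/b\in P$.

The proof computes no residues. Suppose that $s_0$ is a pole that is not resonant. Among the points that contribute to it, we choose one where $\dim L_x$ is maximal. Near that point we construct a symmetry of the hypersurface that fixes all the contributing points and that rescales the measure $|f|^{s_0}|dx|$. This forces the contribution to vanish.

\subsection{Applications}
We recall the two forms of the strong monodromy conjecture.

\begin{conjA}[Denef--Loeser]
The motivic zeta function $Z_f(T)$ has poles in the set of roots of $b_f(s)$.
\end{conjA}

\begin{conjB}[Igusa]
Let $k$ be a $p$-adic field, let $\omega$ be a unitary character of $k^{\times}$, and let $\Psi$ be a Schwartz--Bruhat function on $k^n$. Then the real part of every pole of $\int\Psi\,\omega(f)\,|f|^s\,|dx|$ is a root of $b_f(s)$.
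\end{conjB}

Conjecture B is often stated only for almost all completions of a number field. We make no such restriction.

For every logarithmic vector field $\delta$, the operator $\delta-s\,\delta(f)/f$ annihilates $f^s$. One says that $f$ is of \emph{differential linear type} if these operators generate the annihilator of $f^s$ in $\cD[s]$; see \cite{Na}. In this case every resonant number is a root of $b_f$, and we obtain our main application (Theorem~\ref{thm:main} and Corollary~\ref{cor:classes}).

\begin{thm*}
Conjectures A and B hold for every polynomial of differential linear type. In particular, they hold whenever the ideal $(f,\partial_1f,\ldots,\partial_nf)$ is of linear type. They also hold for reduced equations of
\begin{enumerate}
\item tame, strongly Euler-homogeneous and Saito-holonomic divisors;
\item locally quasi-homogeneous free divisors;
\item locally quasi-homogeneous divisors whose singular locus has dimension at most one.
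\end{enumerate}
\end{thm*}

\noindent Examples include the discriminants of finite reflection groups, of stable maps in Mather's nice dimensions, and of representation spaces of Dynkin quivers. We prove Conjecture A in its local, relative and $\gal$-equivariant form. It implies the corresponding statements for the Hodge and topological zeta functions.

We do not prove the conjectures in general. Our hypothesis excludes, for instance, isolated singularities that are not quasi-homogeneous. Nor do we compare the orders of the poles with the multiplicities of the roots.

The closest earlier result is due to Walther \cite{Wa}. He proved that the divisors in class (1) are of differential linear type, and he used the first order annihilator to produce the root $-n/d$ for indecomposable tame hyperplane arrangements. Together with the reduction of Budur, Musta\c{t}\u{a} and Teitler \cite{BMT}, this gives the strong conjecture for tame arrangements. Proposition~\ref{prop:root} is a local version of his argument. Bath and Veys \cite{BV} used logarithmic vector fields to prove Conjecture A for a class of homogeneous polynomials in three variables. What is new here is the cancellation of poles for arbitrary hypersurfaces, without an explicit resolution. The idea of studying a $p$-adic residue as a distribution that transforms under a symmetry group goes back to the work of Igusa and of Kimura, Sato and Zhu \cite{KSZ} on prehomogeneous vector spaces.

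Other known cases of the strong conjecture include plane curves \cite{Lo}, hyperplane arrangements \cite{Arr}, and poles of order at least $n-1$ \cite{Es}. For the weaker conjecture on monodromy eigenvalues, see also \cite{LPS}.

\subsection{Plan of the paper}
In Section~\ref{sec:sym} we define resonance and construct the local symmetries (Proposition~\ref{prop:symmetry}). In Section~\ref{sec:resonance} we prove the resonance theorem. The $p$-adic case is short and serves as a model. The motivic case takes three steps: we localize a pole on a single arc, we descend the symmetry to the field of definition of a finite jet of that arc, and we apply it to the ball defined by this jet. In Section~\ref{sec:appli} we deduce Conjectures A and B for polynomials of differential linear type and give examples.

\subsection{Notation}\label{ss:notation}
We fix an open subscheme $X$ of $\A^n_k$ such that the zero locus $X_0$ of $f$ in $X$ is non-empty. From now on, $\Res(f)$, $b_f$, the zeta functions and the condition of differential linear type all refer to the restriction of $f$ to $X$. The local forms of our results follow by shrinking $X$. Since $X_0\neq\emptyset$, we have $b_f(-1)=0$.

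For a Noetherian scheme $B$, we write $\gro(\Var_B)$ for the Grothendieck ring of $B$-schemes of finite type, $\LL$ for the class of the affine line, and $\cM_B=\gro(\Var_B)[\LL^{-1}]$. The equivariant versions $\gro^{\gal}(\Var_B)$ and $\cM^{\gal}_B$ are as in \cite[\S5.1]{NP}.

We denote by $\cL_m(X)$ the scheme of jets modulo $t^{m+1}$, by $\cL(X)$ the scheme of arcs, and by $\pi_m:\cL(X)\to\cL_m(X)$ the truncation. The leading coefficient of a non-zero power series in $t$ is denoted by $\ac$. For $j\geq1$ we set
$$\mathcal X_j=\{\gamma\in\cL_j(X)\,|\,\ord f(\gamma)=j\},$$
and we view this as a scheme over $X_0\times\Gm$ by means of $\gamma\mapsto(\gamma(0),\ac f(\gamma))$. The motivic zeta function is
$$Z_f(T)=\sum_{j\geq1}[\mathcal X_j]\,\LL^{-nj}T^j\ \in\ \cM_{X_0\times\Gm}[[T]].$$
Forgetting the map to $\Gm$ gives the naive motivic zeta function. If $k$ contains all roots of unity, then replacing $\mathcal X_j$ by its fiber over $1\in\Gm$, with the action $\gamma(t)\mapsto\gamma(\zeta t)$ of $\mu_j$, gives the equivariant zeta function $Z^{\gal}_f(T)\in\cM^{\gal}_{X_0}[[T]]$.

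\section{Logarithmic symmetries}\label{sec:sym}

\subsection{The rank of a point}
Let $\Theta\subset k[x_1,\ldots,x_n]^n$ be the module of logarithmic vector fields. For $r\geq0$, let $I_r$ be the ideal of $(r+1)\times(r+1)$ minors of a matrix whose columns generate $\Theta$. It is a Fitting ideal of the cokernel of this matrix. Hence it does not depend on the choice of generators or coordinates, and it commutes with base change.

Let $F$ be an extension of $k$ and let $x\in X(F)$. We write $\hO_x$ for the completed local ring of $X_F$ at $x$, and $\Theta_x$ for the module of continuous $F$-derivations of $\hO_x$ that preserve $(f)$. Since $\Theta$ is the kernel of $(\delta,a)\mapsto\delta(f)-af$, flatness gives $\Theta_x=\Theta\otimes\hO_x$. The \emph{rank} $\rk(x)$ is the dimension of the image $L_x$ of $\Theta_x$ in the tangent space at $x$. We will use two of its properties:
\begin{itemize}
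\item $\rk(x)\leq r$ if and only if $I_r$ vanishes at $x$;
\item $\rk(x)$ depends only on the $F$-algebra $\hO_x$ and its ideal $(f)$.
\end{itemize}

The next lemma is the formal version of K.~Saito's local triviality along logarithmic strata \cite[\S3]{Sa}.

\begin{lemma}\label{lemm:split}
Let $x\in X_0(F)$ be a point of rank $r$, and set $d=n-r$. There are coordinates $z_1,\ldots,z_d,v_1,\ldots,v_r$ on $\hO_x$ such that
$$f=u\cdot g(z),\qquad u(x)=1,$$
and such that every element of the module $\Theta_g$ of logarithmic vector fields of $g\in F[[z]]$ vanishes at the origin. The module $\Theta_x$ is generated by $\Theta_g$ and the fields $\partial/\partial v_i$. The ideal $I_r\hO_x$ is generated by the coefficients of the elements of $\Theta_g$.
\end{lemma}
\begin{proof}
A logarithmic vector field that does not vanish at $x$ equals $\partial/\partial v_1$ in suitable formal coordinates. If $\partial f/\partial v_1=af$, then
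$$f=\exp\Big(\int_0^{v_1}a\,dv_1\Big)\cdot f|_{v_1=0}.$$
We repeat this for $f|_{v_1=0}$, and so on, until we reach a series $g(z)$ all of whose logarithmic vector fields vanish at the origin. By flatness of $F[[z]]\to F[[z,v]]$, the module $\Theta_x$ is generated by $\Theta_g$ and the $\partial/\partial v_i$. So the number of variables $v_i$ is $r$. Computing minors with these generators gives the last assertion.
\end{proof}

\subsection{Resonance}
Let $x\in X_0(F)$, and let $\delta\in\Theta_x$ vanish at $x$. Then $\delta$ acts on $\fm_x/\fm_x^2$. It preserves $L_x^{\perp}$, because $\Theta_x$ is closed under brackets. We define $\tau(\delta)$ and $\chi(\delta)$ as in the introduction.

\begin{definition}
A rational number $s_0$ is \emph{resonant at $x$} if $\tau(\delta)+s_0\chi(\delta)=0$ for every $\delta\in\Theta_x$ that vanishes at $x$. We denote by $\Res(f)$ the set of rational numbers that are resonant at some point of $X_0$ with values in some extension of $k$.
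\end{definition}

In the coordinates of Lemma~\ref{lemm:split}, the space $L_x^{\perp}$ is spanned by the $z_i$. Both $\tau$ and $\chi$ vanish on $\fm_x\Theta_x$. Thus $s_0$ is resonant at $x$ if and only if
\begin{equation}\label{eq:resonance}
(\dv\delta)(0)+s_0\,(\delta(g)/g)(0)=0\qquad\text{for all }\delta\in\Theta_g.
\end{equation}
If $\tau=\chi=0$ at $x$, then every rational number is resonant at $x$. Otherwise at most one is.

\subsection{From vector fields to automorphisms}

\begin{prop}\label{prop:symmetry}
Let $K$ be an extension of $k$ that is complete with respect to a discrete valuation, with uniformizer $\varpi$. Let $x\in X_0(K)$ be a point of rank $r$ at which $\tau$ and $\chi$ are not both zero. Then there exist integers $w$ and $e$ such that
\begin{enumerate}
\item[(a)] $e>0$ and $-w/e$ is resonant at $x$, or
\item[(b)] $e=0$ and $w>0$,
\end{enumerate}
and there exist a germ $\varphi$ of a $K$-analytic automorphism of $(K^n,x)$ and a germ $\epsilon$ of a $K$-analytic function at $x$ such that
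$$f\circ\varphi=\epsilon f,\qquad \epsilon(x)=\varpi^e,\qquad \det d\varphi(x)=\varpi^w,\qquad \varphi\equiv\mathrm{id}\pmod{I_r}.$$
\end{prop}
\begin{proof}
We use the notation of Lemma~\ref{lemm:split}, with $F=K$. Let $H$ be the affine group scheme over $K$ of pairs $(\phi,\epsilon)$, where $\phi$ is a formal change of the coordinates $z$ that fixes the origin and $\epsilon$ is an invertible power series in $z$. Let $H_j$ be the algebraic group obtained by taking $\phi$ modulo $(z)^{j+1}$ and $\epsilon$ modulo $(z)^j$. Then $H=\varprojlim H_j$, we have $H_1=\GL_d\times\Gm$, and the kernels of the maps $H_{j+1}\to H_j$ are unipotent.

Let $G\subset H$ be the closed subgroup defined by $g\circ\phi=\epsilon g$, and let $G_j$ be its image in $H_j$. Then $G=\varprojlim G_j$, and each map $G_{j+1}\to G_j$ is surjective with unipotent kernel. Let $S$ be the identity component of the image of
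$$G\to\Gm^2:(\phi,\epsilon)\mapsto(\det d\phi(0),\epsilon(0)).$$
Every $\delta\in\Theta_g$ defines a tangent vector of $G$ at the identity, so that $(\tau(\delta),\chi(\delta))$ lies in the Lie algebra of $S$. In particular, $S$ is a non-trivial split torus. If $S$ contains $\Gm\times\{1\}$, then it has a cocharacter $(w,e)$ as in (b). Otherwise $S$ is the image of a cocharacter $(w,e)$ with $e>0$. In that case $e\tau-w\chi$ vanishes on $\Theta_g$, and (a) holds.

After replacing $(w,e)$ by a positive multiple, we can lift it to a cocharacter of $G_1$. Indeed, the maximal split central torus of a Levi subgroup of the identity component of $G_1$ maps onto $S$. In characteristic zero, every extension of $\Gm$ by a unipotent group splits. So we can lift successively to all the groups $G_j$, and we obtain a homomorphism $\lambda:\Gm\to G$.

Lifting eigenvectors through the quotients $K[[z]]/(z)^j$, we may choose the coordinates $z_i$ so that $\lambda$ acts diagonally, with weights $a_i$. The generator $\sum a_iz_i\,\partial/\partial z_i$ of $\lambda$ belongs to $\Theta_g$. By Lemma~\ref{lemm:split}, $z_i$ lies in $I_r\hO_x$ whenever $a_i\neq0$. Therefore
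$$(z,v)\mapsto(\varpi^{a_1}z_1,\ldots,\varpi^{a_d}z_d,v)$$
is a formal automorphism with all the properties in the statement.

It remains to make it convergent. Let $h_1,\ldots,h_l$ generate $I_r$. In the standard coordinates on $\A^n$, the conditions
\begin{equation}\label{eq:system}
f(\varphi_1,\ldots,\varphi_n)=\epsilon f,\qquad \varphi_i-x_i=\sum_j\theta_{ij}h_j
\end{equation}
form a system of polynomial equations in the unknowns $\varphi_i$, $\epsilon$ and $\theta_{ij}$. We have found a solution in $\hO_x$. By Artin approximation \cite[1.10]{Ar}, there is a solution in the henselization of the local ring of $X_K$ at $x$ that agrees with it modulo $\fm_x^2$. Elements of the henselization converge near $x$, by the implicit function theorem.
\end{proof}

The congruence $\varphi\equiv\mathrm{id}$ will be used as follows. Let $C$ be a set of points near $x$. The map $\varphi$ preserves ranks, because it induces isomorphisms of completed local rings that preserve $(f)$. It also fixes every point of rank at most $r$. Hence
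\begin{equation}\label{eq:samepoints}
C\text{ and }\varphi(C)\text{ contain the same points of rank at most }r.
\end{equation}

\section{The resonance theorem}\label{sec:resonance}

\subsection{The $p$-adic case}
Assume in this subsection that $k$ is a finite extension of $\Q_p$, with uniformizer $\varpi$ and with $q$ elements in its residue field. Fix a unitary character $\omega$ of $k^{\times}$. For a Schwartz--Bruhat function $\Psi$ on $X(k)$, we set
$$Z(\Psi,s)=\int_{X(k)}\Psi\,\omega(f)\,|f|^s\,|dx|.$$
By Igusa's theorem \cite[8.2.1]{Ig}, this is a rational function of $q^{-s}$ whose poles have rational real parts and order at most $n$.

\begin{theorem}\label{thm:padic}
The real part of every pole of $Z(\Psi,s)$ lies in $\Res(f)$.
\end{theorem}
\begin{proof}
Let $s_0$ be a pole, and let $m\geq1$ be its maximal order as $\Psi$ varies. Let $R(\Psi)$ be the coefficient of $(s-s_0)^{-m}$ in $Z(\Psi,s)$. Then $R$ is a non-zero distribution with support in $X_0(k)$. Choose a point $x$ in this support whose rank $r$ is maximal.

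Suppose that $\operatorname{Re}(s_0)$ is not resonant at $x$. Then Proposition~\ref{prop:symmetry} applies, and in both of its cases we have $w+e\operatorname{Re}(s_0)\neq0$. Let $B$ be a compact open neighborhood of $x$ that is mapped injectively into $X(k)$ by $\varphi$, on which \eqref{eq:system} holds, and on which $|\det d\varphi|$, $|\epsilon|$ and $\omega(\epsilon)$ are constant. For every compact open subset $C$ of $B$, a change of variables gives
$$R(\mathbf 1_{\varphi(C)})=\omega(\varpi)^e\,q^{-w-es_0}\,R(\mathbf 1_C).$$
On the other hand, $\mathbf 1_{\varphi(C)}$ and $\mathbf 1_C$ agree on the support of $R$, by \eqref{eq:samepoints} and the choice of $r$. Thus $R(\mathbf 1_{\varphi(C)})=R(\mathbf 1_C)$. The factor above has absolute value different from $1$, so $R(\mathbf 1_C)=0$ for all $C$. This contradicts the fact that $x$ lies in the support of $R$.
\end{proof}

\subsection{Zeta functions of cylinders}
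We return to an arbitrary field $k$ of characteristic zero. Our goal is the following result.

\begin{theorem}\label{thm:motivic}
The series $Z_f(T)\in\cM_{X_0\times\Gm}[[T]]$ has poles in $\Res(f)\cup\{-1\}$.
\end{theorem}

As in the $p$-adic case, we must allow arbitrary test functions. Let $F$ be an extension of $k$. A \emph{cylinder over $F$} of level $m$ is a set $C=\pi_m^{-1}(W)\subset\cL(X_F)$, where $W$ is a constructible subset of $\cL_m(X_F)$. For $j\geq0$, let $C_j$ be the cylinder of arcs in $C$ along which $f$ has order $j$. For all sufficiently large $l$, the function $\ac f$ is defined on $\pi_l(C_j)$, and the class
$$\mu(C_j)=[\pi_l(C_j)]\,\LL^{-nl}\ \in\ \cM_{\Spec F\times\Gm}$$
does not depend on $l$. We set
$$Z_C(T)=\sum_{j\geq0}\mu(C_j)\,T^j.$$
This series is additive in $C$. If we take $C=\cL(X_F)$ and also remember the map to $\cL_m(X_F)$, we obtain a series
$$Z^{(m)}(T)\in\cM_{\cL_m(X_F)\times\Gm}[[T]].$$
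For $F=k$, the restriction of $Z^{(0)}$ to $X_0$ is $Z_f$.

A point $\xi$ of $\cL_m(X_F)$, with residue field $\kappa(\xi)$, defines a cylinder $B_\xi$ over $\kappa(\xi)$, which consists of the arcs with $m$-jet $\xi$. We call it a \emph{ball}. The fiber of $Z^{(m)}$ at $\xi$ is $Z_{B_\xi}$.

Choose a log resolution $h:Y\to X$ of $f$ that is an isomorphism over $X\setminus X_0$. Write $\sum_iN_iE_i$ for the divisor of $f\circ h$ and $\sum_i(\nu_i-1)E_i$ for the relative canonical divisor. We set
$$Q(T)=\prod_i(1-\LL^{-\nu_i}T^{N_i}).$$

\begin{lemma}\label{lemm:rational}
For all $F$ and $m$, the series $Q\cdot Z^{(m)}$ is a polynomial. Hence so is $Q\cdot Z_C$, for every cylinder $C$.
\end{lemma}
\begin{proof}
This is the usual computation of Denef and Loeser. For a tuple $a=(a_i)$ of nonnegative integers, let $Y_a$ be the cylinder of arcs on $Y_F$ that have contact order $a_i$ with $E_i$ for every $i$. Let $\mu_a$ be its measure, taken relative to $\cL_m(X_F)\times\Gm$ by means of $\pi_m\circ h$ and $\ac(f\circ h)$. By \cite[3.4]{DL99}, at every sufficiently high level, $h$ maps the jets of $Y_a$ onto their image by a piecewise trivial fibration in affine spaces of dimension $\sum a_i(\nu_i-1)$. The images of the $Y_a$ partition the arcs on $X_F$ along which $f$ is not zero. Therefore
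$$Z^{(m)}(T)=\sum_a\mu_a\,\LL^{-\sum a_i(\nu_i-1)}\,T^{\sum a_iN_i}.$$

Locally on $Y$, there are \'etale coordinates $y$ in which $f\circ h$ is a unit times $\prod y_i^{N_i}$. Suppose that $a_i>m$, and let $a'$ be obtained from $a$ by adding $1$ to $a_i$. In such a chart, multiplying the coordinate $y_i$ by $t$ maps $Y_a$ bijectively onto $Y_{a'}$. It changes neither the $m$-jet nor $\ac(f\circ h)$. Thus $\mu_{a'}=\LL^{-1}\mu_a$. Summing the resulting geometric series proves the lemma.
\end{proof}

Let $\Sigma\subset\Z[\LL^{\pm1}][T]$ be the set of finite products of factors $1-\LL^{-a}T^b$ with $b>0$ and $-a/b\in\Res(f)\cup\{-1\}$. We call a cylinder $C$ \emph{good} if $\sigma Z_C$ is a polynomial for some $\sigma\in\Sigma$, and \emph{bad} otherwise. This notion refers to the field over which $C$ is given. We will prove that all cylinders are good.

\begin{lemma}\label{lemm:spread}
Let $W$ be a constructible subset of $\cL_m(X_F)$ such that the ball $B_\xi$ is good for every point $\xi$ of $W$. Then there exists $\sigma\in\Sigma$ such that the restriction of $\sigma Z^{(m)}$ to $W$ is a polynomial. In particular, $\pi_m^{-1}(W)$ is good.
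\end{lemma}
\begin{proof}
By additivity and Noetherian induction, we may assume that $W$ is an integral subvariety, and we may replace it by a dense open subset. Let $\xi$ be its generic point, and choose $\sigma\in\Sigma$ such that $\sigma Z_{B_\xi}$ is a polynomial.

By Lemma~\ref{lemm:rational}, every coefficient of $\sigma Z^{(m)}$ of large degree is a linear combination of the preceding $\deg Q$ coefficients. So it suffices to make $\deg Q$ consecutive coefficients of large degree vanish over $W$. They vanish over $\xi$. The ring $\cM_{\xi\times\Gm}$ is the direct limit of the rings $\cM_{U\times\Gm}$, where $U$ runs through the dense open subsets of $W$ \cite[3.4]{NS}. Hence these finitely many coefficients vanish over some $U$.
\end{proof}

The next lemma allows us to use the symmetries of type (b) without dividing by $\LL^w-1$. It is the reason why $-1$ appears in Theorem~\ref{thm:motivic}.

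\begin{lemma}\label{lemm:torsion}
Let $C$ be a cylinder. Suppose that $(1-\LL^{-w})\sigma Z_C$ is a polynomial for some $w>0$ and some $\sigma\in\Sigma$. Then $C$ is good.
\end{lemma}
\begin{proof}
Consider the class of $\sigma Z_C$ in the module of power series modulo polynomials. It is killed by $1-\LL^{-w}$. It is also killed by $Q$, and hence by its multiple $\prod_i(1-\LL^{-w\nu_i}T^{wN_i})$. Modulo $1-\LL^{-w}$, this product is congruent to $\prod_i(1-\LL^{-wN_i}T^{wN_i})$, which lies in $\Sigma$.
\end{proof}

\subsection{Step 1: bad arcs}\label{ss:badarcs}
Let $C$ be a bad cylinder over $F$, of level $m_0$. By Lemma~\ref{lemm:spread}, there is a point $\xi_{m_0}\in\pi_{m_0}(C)$ whose ball is bad. We can view this ball as a cylinder of level $m_0+1$ over $\kappa(\xi_{m_0})$, and apply the lemma again. Continuing in this way, we find a compatible sequence of points
$$\xi_m\in\cL_m(X_F),\qquad m\geq m_0,$$
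such that every ball $B_{\xi_m}$ is bad. We call such a sequence a \emph{bad arc}. The fields $\kappa_m=\kappa(\xi_m)$ form an increasing chain. If $\kappa$ is their union, then the sequence defines an arc $\gamma\in X(\kappa[[t]])$, which lies in $C$. We have shown that \emph{every bad cylinder contains a bad arc}.

The \emph{rank} of an arc $\gamma\in X(\kappa[[t]])$ is the rank of the associated point of $X(\kappa((t)))$. Note that a bad arc satisfies $f(\gamma)=0$. Otherwise $\ord f$ would be constant on $B_{\xi_m}$ for large $m$, and this ball would be good.

Suppose now, for a contradiction, that there is a bad cylinder over some extension of $k$. Among all bad arcs over all extensions of $k$, we choose one of maximal rank $r$, and we keep the notation $\xi_m$, $\kappa_m$, $\kappa$, $\gamma$ for it. Then
\begin{equation}\label{eq:maximal}
\text{every cylinder that contains no arc of rank at most }r\text{ is good.}
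\end{equation}

We have $\Res(f)\neq\Q$, since otherwise $Q\in\Sigma$ and all cylinders are good. So $\tau$ and $\chi$ are not both zero at $\gamma$. We apply Proposition~\ref{prop:symmetry} with $K=\kappa((t))$, $\varpi=t$ and $x=\gamma$. This gives integers $w,e$ and convergent series $\varphi$, $\epsilon$, $\theta_{ij}$ that satisfy \eqref{eq:system}.

\subsection{Step 2: descent of the symmetry}
The map $\varphi$ is defined over $\kappa((t))$, whereas $B_{\xi_m}$ is only known to be bad over $\kappa_m$. Extension of scalars need not be injective on Grothendieck rings. We therefore replace $\varphi$ by a map that is defined over some $\kappa_m((t))$.

Set $R=\bigcup_m\kappa_m[[t]]$. This is a discrete valuation ring with completion $\kappa[[t]]$. It is excellent, because its fraction field has characteristic zero.

\begin{lemma}\label{lemm:descent}
There exist integers $m\geq M>0$, points $c,c'\in\kappa_m[[t]]^n$, a matrix $A\in\GL_n(\kappa_m((t)))$ and a tuple $\eta\in(\kappa_m[y][[t]])^n$ with the following properties.
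\begin{enumerate}
\item We have $c\equiv\gamma \bmod t^M$ and $c'\equiv\gamma\bmod t$. The entries of $t^MA$ lie in $t\kappa_m[[t]]$, and $\ord\det A=w$.
\item The map $\Phi$ defined by
$$\Phi(c+t^My)=c'+t^MA\,(y+t\eta(y))$$
satisfies $f(\Phi(c+t^My))=t^e(1+t\rho(y))\,f(c+t^My)$ for some $\rho\in\kappa_m[y][[t]]$.
\item The map $\Phi$ is congruent to the identity modulo the ideal generated by $I_r$ in $\kappa_m[y][[t]][1/t]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $A\in\GL_n(R[1/t])$ such that $A^{-1}d\varphi(\gamma)$ is integral and congruent to $1$ modulo $t$. Then $\ord\det A=w$. Let $M$ be large, and choose $c\in R^n$ with $c\equiv\gamma\bmod t^M$.

Since $\varphi$ converges, the orders of its Taylor coefficients at $\gamma$ are bounded below by a linear function of the degree. For large $M$, the terms of degree at least two therefore contribute to $\varphi(c+t^My)$ an element of $t^{M+1}A\,(\kappa[y][[t]])^n$. Choose $c'\in R^n$ congruent to $\gamma+d\varphi(\gamma)(c-\gamma)$ modulo $t^{M+1}A\,\kappa[[t]]^n$. Then (1) holds, and
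$$\varphi(c+t^My)=c'+t^MA\,(y+t\eta(y))$$
with $\eta\in(\kappa[y][[t]])^n$. In the same way, for large $M$ and a suitable $N$, we can write
$$\epsilon(c+t^My)=t^e(1+t\rho(y)),\qquad \theta_{ij}(c+t^My)=t^{-N}\vartheta_{ij}(y)$$
with $\rho,\vartheta_{ij}\in\kappa[y][[t]]$.

Substitute these expressions in \eqref{eq:system} and clear the powers of $t$ in the denominators. We obtain a system of polynomial equations in the unknowns $\eta_i$, $\rho$, $\vartheta_{ij}$, with coefficients in $R[y]$. It has a solution in the $t$-adic completion $\kappa[y][[t]]$ of $R[y]$.

For an ideal in an excellent ring, every polynomial system that is solvable in the completion is solvable in the henselization along that ideal \cite[Tag 0AH5]{St}. The henselization of the pair $(R[y],(t))$ is the direct limit of the henselizations of the pairs $(\kappa_m[[t]][y],(t))$, and each of these maps to $\kappa_m[y][[t]]$. So our system has a solution in $\kappa_m[y][[t]]$ for all large $m$. Any such solution gives (2) and (3).
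\end{proof}

\subsection{Step 3: the cancellation}
Let $B$ be the cylinder over $\kappa_m$ of arcs that are congruent to $c$ modulo $t^M$. It contains the bad ball $C=B_{\xi_m}$. By Lemma~\ref{lemm:descent}(1), $\Phi$ maps $B$ into the arc space of $X_{\kappa_m}$.

We compute the effect of $\Phi$ on measures. The map $y\mapsto c+t^My$ multiplies the measure of a cylinder by $\LL^{-nM}$. The map $y\mapsto y+t\eta(y)$ induces compatible automorphisms of all the jet schemes of $\A^n$, so it preserves cylinders and their measures. By the elementary divisor theorem, the injective map $y\mapsto c'+t^MAy$ takes cylinders to cylinders and multiplies their measures by $\LL^{-nM-w}$. Finally, $\Phi$ adds $e$ to $\ord f$ and preserves $\ac f$, by Lemma~\ref{lemm:descent}(2). Hence $\Phi(C)$ is a cylinder over $\kappa_m$, and $Z_{\Phi(C)}=\LL^{-w}T^eZ_C$. By additivity,
\begin{equation}\label{eq:cancel}
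(1-\LL^{-w}T^e)\,Z_C=Z_{C\setminus\Phi(C)}-Z_{\Phi(C)\setminus C}.
\end{equation}

Let $\alpha$ be an arc in $B$ over an extension $\kappa'$ of $\kappa_m$. Near $\alpha$, the map $\Phi$ is a $\kappa'((t))$-analytic isomorphism that multiplies $f$ by a unit. Thus $\alpha$ and $\Phi(\alpha)$ have the same rank. If this rank is at most $r$, then $\Phi(\alpha)=\alpha$ by Lemma~\ref{lemm:descent}(3). Therefore neither of the cylinders on the right hand side of \eqref{eq:cancel} contains an arc of rank at most $r$. By \eqref{eq:maximal}, both are good.

It follows that $(1-\LL^{-w}T^e)\sigma Z_C$ is a polynomial for some $\sigma\in\Sigma$. In case (a) of Proposition~\ref{prop:symmetry}, the factor $1-\LL^{-w}T^e$ lies in $\Sigma$, so $C$ is good. In case (b), $C$ is good by Lemma~\ref{lemm:torsion}. This is a contradiction, and we conclude that all cylinders are good. Applying Lemma~\ref{lemm:spread} with $F=k$, $m=0$ and $W=X_0$ completes the proof of Theorem~\ref{thm:motivic}. \hfill\qed

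\subsection{The monodromy action}
The motivic volume of Hrushovski and Kazhdan recovers the $\gal$-action from the map to $\Gm$.

\begin{cor}\label{cor:equivariant}
Assume that $k$ contains all roots of unity. Then $Z^{\gal}_f(T)\in\cM^{\gal}_{X_0}[[T]]$ has poles in $\Res(f)\cup\{-1\}$.
\end{cor}
\begin{proof}
Let $V$ be an $X_0$-scheme with a good action of $\mu_j$. We view the contracted product $V\times^{\mu_j}\Gm$ as a scheme over $\Gm$ by means of $(v,\lambda)\mapsto\lambda^j$. This construction turns linear actions into vector bundles, so it defines a $\Z[\LL]$-linear map
$$\iota:\gro^{\gal}(\Var_{X_0})\to\gro(\Var_{X_0\times\Gm}).$$
The maps $(\gamma,\lambda)\mapsto\gamma(\lambda t)$ show that $\iota(Z_f^{\gal})=Z_f$. It therefore suffices to prove that $\iota$ is injective; it then stays injective after inverting $\LL$.

An element of $\gro^{\gal}(\Var_{X_0})$ vanishes if all its fibers do \cite[5.1.1]{NP}. So we may replace $X_0$ by the spectrum of a field $F\supset k$. Compose $\iota$ with the base change along the point $t\in\Gm(F((t)))$ and with the motivic volume of \cite[2.5.1]{NP}. If $V$ is smooth and projective, the resulting $F((t))$-variety has the constant family with fiber $V$ as a smooth proper equivariant model over the Puiseux series. Its volume is thus $[V]$, up to the inversion automorphism of $\gal$, which depends only on conventions. Such classes generate $\gro^{\gal}(\Var_F)$, by equivariant resolution of singularities. Hence $\iota$ has a left inverse.
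\end{proof}

\section{Conjectures A and B for polynomials of linear type}\label{sec:appli}

\subsection{Resonant numbers are roots}

\begin{prop}\label{prop:root}
If $f$ is of differential linear type, then every element of $\Res(f)$ is a root of $b_f(s)$.
\end{prop}
\begin{proof}
Let $s_0$ be resonant at $x\in X_0(F)$, and write $f=u\cdot g(z)$ as in Lemma~\ref{lemm:split}. The differential operators on $X$ act on the local cohomology module $H^d_{(z)}(\hO_x)$. Let $\beta$ be the class of $1/(z_1\cdots z_d)$ in this module. It is non-zero, and it is killed by the $z_i$ and by the $\partial/\partial v_i$.

Let $\delta=\sum a_i\,\partial/\partial z_i$ be an element of $\Theta_g$. The coefficients $a_i$ lie in $(z)$, so they kill $\beta$. Using \eqref{eq:resonance}, we find
$$\delta\beta=-(\dv\delta)(0)\,\beta=s_0\,(\delta(g)/g)\,\beta.$$
The equality of the outer terms also holds for $\delta=\partial/\partial v_i$, and it is $\hO_x$-linear in $\delta$. So it holds for all $\delta\in\Theta_x$. Set $\beta'=u^{s_0}\beta$, which is defined because $u(x)=1$. Then
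$$\big(\delta-s_0\,\delta(f)/f\big)\beta'=0\quad\text{for all }\delta\in\Theta,\qquad\text{and}\qquad f\beta'=0.$$
By our hypothesis, $P(s_0)\beta'=0$ for every $P(s)$ in the annihilator of $f^s$. This annihilator contains an operator of the form $b_f(s)-P_1(s)f$, by the definition of $b_f$. Hence $b_f(s_0)\beta'=0$, and so $b_f(s_0)=0$.
\end{proof}

\begin{theorem}\label{thm:main}
Assume that $f$ is of differential linear type on $X$.
\begin{enumerate}
\item The series $Z_f(T)\in\cM_{X_0\times\Gm}[[T]]$ has poles in the set of roots of $b_f$. If $k$ contains all roots of unity, then the same holds for $Z_f^{\gal}(T)\in\cM^{\gal}_{X_0}[[T]]$.
\item If $k$ is a $p$-adic field, then for all $\omega$ and $\Psi$, the real part of every pole of $Z(\Psi,s)$ is a root of $b_f$.
\end{enumerate}
\end{theorem}
\begin{proof}
Combine Proposition~\ref{prop:root} and the equality $b_f(-1)=0$ with Theorem~\ref{thm:motivic}, Corollary~\ref{cor:equivariant} and Theorem~\ref{thm:padic}.
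\end{proof}

\subsection{Classes of divisors}
We recall some terminology for a reduced divisor $D$ on a complex manifold. It is \emph{free} if its sheaf of logarithmic vector fields is locally free. It is \emph{tame} if $\Omega^i(\log D)$ has projective dimension at most $i$ for all $i$; free divisors are tame. It is \emph{Saito-holonomic} if its stratification by the leaves of the logarithmic vector fields is locally finite. It is \emph{strongly Euler-homogeneous} if $\chi\neq0$ at every point of $D$. Finally, it is \emph{locally quasi-homogeneous} if, at every point, it has a weighted homogeneous equation with positive weights in suitable local coordinates. The last condition implies the preceding two.

We apply these notions to $X_0$ by descending $f$ and $X$ to a finitely generated field and embedding that field in $\C$. By faithful flatness, differential linear type can be checked after this base change, on analytic germs.

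\begin{cor}\label{cor:classes}
The conclusions of Theorem~\ref{thm:main} hold if the ideal $(f,\partial_1f,\ldots,\partial_nf)$ is of linear type, that is, if its symmetric algebra equals its Rees algebra. They also hold if $f$ is reduced and $X_0$ satisfies one of the following conditions.
\begin{enumerate}
\item It is tame, strongly Euler-homogeneous and Saito-holonomic.
\item It is free and locally quasi-homogeneous.
\item It is locally quasi-homogeneous and its singular locus has dimension at most one.
\end{enumerate}
\end{cor}
\begin{proof}
We check in each case that $f$ is of differential linear type.

The first case is well known \cite{CN,Na}. Filter $\cD[s]$ by giving order one to $s$ and to the $\partial_i$. The symbol of an operator that kills $f^s$ is a homogeneous relation between $f,\partial_1f,\ldots,\partial_nf$. By hypothesis it is a combination of linear relations, and these are the symbols of the operators $\delta-s\,\delta(f)/f$. One concludes by induction on the order.

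In case (1), the fact that the annihilator of $f^s$ is generated by operators of order one is Walther's theorem \cite[3.26]{Wa}. Case (2) is a special case, due to Calder\'on-Moreno and Narv\'aez-Macarro \cite{CN}.

For (3), it suffices to prove that $X_0$ is tame. We work at a singular point, so that $n\geq2$, with a local equation $f$ and a vector field $E$ such that $E(f)=f$. Let $N^i$ be the kernel of $df\wedge$ on $\Omega^i$. There is an exact sequence
$$0\to N^i\to f\,\Omega^i(\log X_0)\xrightarrow{\ (df/f)\wedge\ }N^{i+1}\to0,$$
which is split by contraction with $E$. So it is enough to show that $N^i$ has projective dimension at most $i-1$ for $i\geq1$. The critical locus of $f$ has codimension at least $n-1$, so the Koszul complex $(\Omega^\bullet,df\wedge)$ is exact in degrees at most $n-2$. This gives the bound for $i\leq n-2$. The module $N^{n-1}$ is a second syzygy over a regular local ring of dimension $n$, and $N^n$ is free.
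\end{proof}

\subsection{Examples}

\begin{exam}
The discriminants of finite reflection groups, and of stable map germs $(\C^a,0)\to(\C^n,0)$ with $a\geq n$ in Mather's nice dimensions, are free and locally quasi-homogeneous; see \cite{CNM,Sa}. This includes the discriminants of the versal deformations of the simple singularities. Thus Conjectures A and B hold for their weighted homogeneous equations.

The resonance theorem also gives explicit lists. Let $f$ be the discriminant of the generic monic polynomial of degree $n\geq2$. At every point of $X_0$, it is a unit times a product of discriminants of types $A_{j-1}$ in separate variables, with $2\leq j\leq n$. The Euler field of such a factor has $\tau=2+\cdots+j$ and $\chi=j(j-1)$. Hence all the poles are of the form $-\frac12-\frac1j$, in the Grothendieck ring and, for their real parts, over every $p$-adic field.
\end{exam}

\begin{exam}
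Consider the space of representations of a Dynkin quiver whose dimension vector is a positive root. The complement of the open orbit is a linear free divisor, and it is strongly Euler-homogeneous \cite{GMS}. It is Saito-holonomic because there are only finitely many orbits. So Corollary~\ref{cor:classes}(1) applies.
\end{exam}

\begin{exam}
Let $f$ be the equation of a reduced projective hypersurface with isolated quasi-homogeneous singularities. Its affine cone satisfies condition (3) of Corollary~\ref{cor:classes}. Thus Conjectures A and B hold for $f$ in any number of variables. For three variables, compare \cite{BV}.
\end{exam}

\end{document}
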